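\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Homeo}{\mathrm{Homeo}_\partial}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\HFI}{H^{\mathrm{FI}}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\an}[1]{$\langle\,\text{#1}\,\rangle$}

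\begin{document}
\title{\Large\bfseries Homological stability for homeomorphism groups\\ of $4$-manifolds under blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a closed, simply connected topological $4$-manifold. We prove that the homeomorphism groups of the blow-ups $X\# g\CPb$, relative to a disc, are homologically stable as $g\to\infty$ if and only if $b^+(X)=0$. The stable range has slope $\frac12$, which cannot be improved in general. If $b^+(X)>0$, stability fails in degree $b^+(X)$.

For any compact oriented $4$-manifold with non-empty boundary and good fundamental group, whatever its intersection form, we prove stability for the groups of homeomorphisms that permute the exceptional classes, and representation stability for the Torelli groups. All of the results hold with integral coefficients, and also for the underlying discrete groups.
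\end{abstract}
\tableofcontents

\section{Introduction}

Let $M$ be a compact, connected topological manifold with non-empty boundary, and let $\Homeo(M)$ be the topological group of homeomorphisms with compact support in its interior. The cohomology classes of $B\Homeo(M)$ are the characteristic classes of $M$-bundles with trivialised boundary. If $N$ is a closed manifold of the same dimension, then $M$ is a boundary connected summand of $M\# N$, and extension by the identity gives a \emph{stabilisation map} $B\Homeo(M)\to B\Homeo(M\# N)$. The basic result about these maps is the following analogue of Harer's theorem for surfaces \cite{Har}.

\begin{thm}[\cite{GRW,Kup15}]\label{t:classical}
Let $n\geq3$, let $N=S^n\times S^n$ and let $M=D^{2n}\# gN$. For diffeomorphisms and for homeomorphisms, the stabilisation map is an isomorphism on homology in a range of degrees growing linearly with $g$.
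\end{thm}

In dimension four there is a smaller summand, $N=\CPb$, and adding it is the operation of \emph{blowing up} a point. The proof of Theorem \ref{t:classical} uses hyperbolic summands of the intersection form and the Whitney trick, and neither is available here. This paper decides when the homology of the homeomorphism group of a simply connected $4$-manifold stabilises under blow-up.

\paragraph{\an{i.} Simply connected manifolds.}
For a closed, oriented $4$-manifold $X$, write $X_g$ for $X\# g\CPb$ with an open disc removed. Homology has integral coefficients unless we say otherwise.

\begin{thm}[Special case of Theorems \ref{tA} and \ref{tC}]\label{t:intro}
Let $X$ be a closed, oriented, simply connected topological $4$-manifold, and consider the stabilisation map
\[
H_k(B\Homeo(X_g))\longrightarrow H_k(B\Homeo(X_{g+1})).
\]
\begin{itemize}
\item[(a)] If $b^+(X)=0$, it is an isomorphism for $k\leq\frac{g-3}2$ and a surjection for $k\leq\frac{g-2}2$.
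\item[(b)] If $b^+(X)>0$, then for $k=b^+(X)$ it fails to be surjective for infinitely many $g$.
\end{itemize}
\end{thm}

Taking $X=S^4$ and reversing orientation gives stability for $\#^g\mathbb{CP}^2$. Part (a) also covers the non-smoothable definite manifolds.

\paragraph{\an{ii.} Homeomorphisms that permute the exceptional classes.}
The failure in (b) comes from the isometry group of the intersection form, and it disappears if homeomorphisms are required to permute the classes of the exceptional spheres. This remains true for every fundamental group that is \emph{good} in the sense of Freedman and Quinn \cite{FQ}. Finite groups and solvable groups are good (see \cite{PRT}), and by a recent preprint of Krushkal \cite{Kru} so are all amenable groups.

\begin{thm}[Special case of Theorem \ref{tA}]
Let $W$ be a compact, connected, oriented $4$-manifold with non-empty boundary and good fundamental group $\pi$. The subgroups of $\Homeo(W\# g\CPb)$ that permute the $g$ exceptional classes in $\pi_2$, up to sign and the action of $\pi$, are homologically stable in the range of Theorem \ref{t:intro}(a).
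\end{thm}

If $\pi_2(W)=0$, the subgroup is the whole group. So Theorem \ref{t:intro}(a) also holds for $X=T^4$ and $X=S^1\times S^3$, for example.

\paragraph{\an{iii.} Torelli groups.}
By the \emph{Torelli group} we mean the subgroup of $\Homeo$ acting trivially on $\pi_1$ and $\pi_2$. For $X_g$ with $X$ simply connected it is the identity component \cite{Qui86,OP}. Here the appropriate statement is representation stability.

\begin{thm}[See Theorem \ref{tB}]
For $W$ as above, the $k$th homology groups of the classifying spaces of the Torelli groups of $W\# g\CPb$ form an $\mathrm{FI}$-module that is presented in degrees at most $2^{k+2}$.
\end{thm}

\paragraph{\an{iv.} Related results.}
Konno and Lin \cite{KL} proved that stability fails for \emph{diffeomorphism} groups of simply connected $4$-manifolds under connected sum with $S^2\times S^2$ or $\mathbb{CP}^2\#\CPb$. Konno's survey \cite{Kon} records the topological category in dimension four as open. Stable mapping class groups of $4$-manifolds were studied by Giansiracusa \cite{Gia}, stabilisation by $\CPb$ was considered by Szymik \cite{Szy}, and Baraglia \cite{Bar} studied the tautological classes of smooth definite $4$-manifolds. To our knowledge, stability under blow-up was open even for $X=S^4$.

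For arbitrary summands, Hatcher and Wahl \cite{HW} proved stability for mapping class groups of $3$-manifolds. Tillmann \cite{Til} proved it in all dimensions for \emph{symmetric} diffeomorphism groups, whose elements permute the summands themselves. A homeomorphism that permutes the exceptional classes need not preserve any given collection of spheres, and most of our work goes into comparing the different collections.

Several of our tools are adapted from earlier work. The complexes of tethered spheres are modelled on those of \cite{GRW}, and we let discrete groups act on them as in \cite{Nar}. Improving a fundamental group by finger moves is Casson's technique \cite{Cas}. Lemma \ref{l:cone} is a simple relative of the nerve theorem of \cite{MvdK}, and the spectral sequence argument for $\mathrm{FI}$-modules follows \cite{Put,CEFN,CE}. The unstable class is a mod $2$ geometric cycle in the sense of \cite{MR}; such cycles were applied to manifold bundles in \cite{Tsh}.

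\paragraph{\an{v.} Open questions.}
We do not know whether Theorem \ref{t:intro}(a) holds for diffeomorphisms, whether the homology in case (b) stabilises in all degrees below $b^+(X)$, or whether the bound $2^{k+2}$ can be made linear. We also do not identify the stable homology.

\paragraph{Outline.}
The results are stated precisely in \S\ref{s:statements}. The formal parts of the argument are collected in \S\ref{s:criteria} and the four-dimensional topology in \S\ref{s:spheres}. These are combined in \S\ref{s:proof} to prove Theorems \ref{tA} and \ref{tB}. In \S\ref{s:unstable} we prove Theorem \ref{tC} and show that the slope $\frac12$ is optimal.

\section{Precise formulation of the main results}\label{s:statements}

Let $W$ be a compact, connected, oriented topological $4$-manifold with non-empty boundary, and put $\pi=\pi_1(W)$. Fix an open subset of $W$ identified with $\bH=\R^3\times[0,\infty)$, and an identification $\R^4=\mathbb C^2$ compatible with the orientation of $W$. Basepoints lie in the contractible set $\partial\bH$. For a positive integer $j$, let $R_j\subset\bH$ be the segment from $b_j=(j,0,0,0)$ to $x_j=(j,0,0,1)$.

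For a finite set $S$ of positive integers, let $M_S$ be the blow-up of $W$ at the points $x_j$ with $j\in S$. We write $[g]=\{1,\dots,g\}$ and $M_g=M_{[g]}$. For $j\in S$, let $E_j\subset M_S$ be the exceptional sphere and let $C_j$ be the preimage of $R_j$. Thus $C_j$ is the union of $E_j$ and an arc to $b_j$, and it determines a class $e_j\in\pi_2(M_S)$. The splitting
\[
\pi_2(M_S)=\pi_2(W)\oplus\bigoplus_{j\in S}\Z[\pi]\,e_j
\]
is orthogonal for the $\Z[\pi]$-valued intersection form $\lambda$, and $\lambda(e_j,e_j)=-1$.

We allow some classes of $W$ to be permuted along with the $e_j$. Fix a subset $\cA\subset\pi_2(W)$, possibly empty, that is a union of $\pm\pi$-orbits of classes $a$ with $\lambda(a,a)=-1$, different orbits being orthogonal. Put
\[
\cE_S=\cA\cup\{\pm\gamma e_j\mid \gamma\in\pi,\ j\in S\}.
\]
A $\pm\pi$-orbit in $\cE_S$ is called a \emph{type}. Two elements of $\cE_S$ are orthogonal exactly when their types differ.

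\begin{defn}\label{d:groups}
Let $G(S)\leq\Homeo(M_S)$ be the subgroup preserving the set $\cE_S$, and let $T(S)\leq G(S)$ be the subgroup acting trivially on $\pi_1$ and $\pi_2$.

For $S\subset S'$, push $\partial\bH$ smoothly inwards along the segments $R_j$ with $j\in S'\sm S$, by an isotopy of embeddings supported near them, until the image misses these segments. This gives an embedding $M_S\hookrightarrow M_{S'}$. Extension by the identity defines the \emph{stabilisation maps} $G(S)\to G(S')$ and $T(S)\to T(S')$, and likewise for $\Homeo$.
\end{defn}

\begin{athm}\label{tA}
If $\pi$ is good, the map $H_k(BG([g]))\to H_k(BG([g+1]))$ is an isomorphism for $g\geq2k+3$ and a surjection for $g\geq2k+2$.
\end{athm}

\begin{athm}\label{tB}
If $\pi$ is good, the groups $H_k(BT(S))$ form an $\mathrm{FI}$-module presented in degrees at most $2^{k+2}$. That is, for every $g$ the stabilisation maps induce an isomorphism
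\[
\operatorname*{colim}_{S\subset[g],\ |S|\leq 2^{k+2}}H_k(BT(S))\;\cong\;H_k(BT([g])).
\]
\end{athm}

\begin{athm}\label{tC}
Let $W$ be the complement of an open disc in a closed, simply connected $X$ with $p=b^+(X)>0$. Suppose that $g\geq2$ and $b^-(X)+g-p=8m+1$ for an integer $m\geq0$. Then $H_p(B\Homeo(M_{g-1}))\to H_p(B\Homeo(M_g))$ is not surjective.
\end{athm}

Theorem \ref{t:intro} follows from Theorems \ref{tA} and \ref{tC} and the next lemma.

\begin{lem}
Suppose that the integer-valued intersection form on $H_2(\widetilde W)=\pi_2(W)$ is negative definite, or that this group is zero. Then we may take $\cA=\{a\mid\lambda(a,a)=-1\}$, and for this choice $G(S)=\Homeo(M_S)$.
\end{lem}

\begin{proof}
For $a,a'\in\cA$, the coefficients of $\lambda(a,a')$ are the integers $a\cdot\gamma a'$. By the Cauchy--Schwarz inequality such an integer is zero unless $a=\pm\gamma a'$, so different orbits are orthogonal. A vector of square $-1$ in an orthogonal sum of negative definite lattices lies in one summand. Hence $\cE_S$ is the set of all $x\in\pi_2(M_S)$ with $\lambda(x,x)=-1$, which every element of $\Homeo(M_S)$ preserves.
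\end{proof}

We will work with discrete groups, using the following theorem of Mather and Thurston.

\begin{thm}[{\cite{Mat,Thu,McD}; see \cite[Corollary 7.9]{Kup19}}]
For any compact topological manifold $M$, the homotopy fibre of $B\Homeo(M)^\delta\to B\Homeo(M)$ is acyclic, where $\delta$ denotes the discrete topology.
\end{thm}

If a subgroup $\Gamma\leq\Homeo(M)$ is a union of path-components, then $B\Gamma^\delta\to B\Gamma$ has the same homotopy fibre, so it is an isomorphism on homology. This applies to $G(S)$ and $T(S)$. Each of Theorems \ref{tA}--\ref{tC} is therefore equivalent to its discrete version. \emph{From now on all groups are discrete.}

\section{Stability and connectivity criteria}\label{s:criteria}

\subsection{A criterion for stability.}

An \emph{$\mathrm{FI}$-module} $V$ is a functor from finite sets and injections to abelian groups. Its \emph{Koszul complex} in degree $n$ is
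\[
K_s(V)_n=\bigoplus_{J\subset[n],\ |J|=s}V([n]\sm J),
\]
with differential the alternating sum of the maps that remove one element from $J$. The homology of this complex is the $\mathrm{FI}$-homology $\HFI_s(V)_n$ of \cite{CE}. The groups $\HFI_0(V)_n$ and $\HFI_1(V)_n$ both vanish exactly when $V([n])$ is the colimit of the $V(S)$ over $S\subsetneq[n]$. If this holds for all $n>d$, then $V$ is \emph{presented in degrees at most $d$}, and by induction $V([n])$ is the colimit over the subsets with $|S|\leq d$.

\begin{thm}[{\cite[Theorem A]{CE}}]\label{t:CE}
If $V$ is presented in degrees at most $d$, then $\HFI_s(V)_n=0$ for all $s\geq1$ and $n\geq s+2d$.
\end{thm}

\begin{prop}\label{p:criterion}
Let $V_q$, $q\geq0$, be $\mathrm{FI}$-modules with $V_0$ constant. Suppose that for each $n$ there is a first-quadrant homological spectral sequence $\sE^r_{s,q}$ such that
\begin{itemize}
\item[(i)] $\sE^\infty_{s,q}=0$ if $2(s+q)\leq n-2$;
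\item[(ii)] $K_\bullet(V_q)_n$ is a subcomplex of $\sE^1_{\bullet,q}$, and the two agree in degrees $s\leq n-3$.
\end{itemize}
Then:
\begin{itemize}
\item[(1)] $V_k$ is presented in degrees at most $d_k=2^{k+2}-2$.
\item[(2)] If the permutations of $[n]$ act trivially on $V_q([n])$ for all $q$ and $n$, then $V_k([n-1])\to V_k([n])$ is surjective for $n\geq2k+3$ and bijective for $n\geq2k+4$.
\end{itemize}
\end{prop}

\begin{proof}
Both statements are clear for $k=0$, and we use induction on $k\geq1$. Let $\epsilon\in\{0,1\}$ and $n\geq2k+3+\epsilon$. We claim that $\HFI_\epsilon(V_k)_n=0$ provided that
\begin{equation}\label{e:need}
\HFI_s(V_q)_n=0\qquad\text{for all }0\leq q<k,\text{ where }s=k+1+\epsilon-q.
\end{equation}
Indeed, these values of $s$ are at most $n-3$, so \eqref{e:need} and (ii) give $\sE^2_{s,q}=0$. These terms are the sources of all higher differentials into $\sE^r_{\epsilon,k}$, and no higher differential leaves it. So $\HFI_\epsilon(V_k)_n=\sE^2_{\epsilon,k}=\sE^\infty_{\epsilon,k}$, which vanishes by (i).

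(1) Let $n>d_k$, so that $n\geq2k+4$. The Koszul complex of a constant module is acyclic, which gives \eqref{e:need} for $q=0$. For $1\leq q<k$ we have $s+2d_q\leq3+2d_{k-1}=d_k+1\leq n$, so Theorem \ref{t:CE} gives \eqref{e:need}.

(2) The hypothesis identifies $V_q(S)$ canonically with $V_q([\,|S|\,])$. The inclusions into $[n]$ define a chain map from $K_\bullet(V_q)_n$ to the acyclic Koszul complex of the constant module with value $V_q([n])$. For $s$ and $q$ as in \eqref{e:need} we have $n-s\geq k+q+2\geq2q+3$. By induction the chain map is therefore injective in degree $s$ and surjective in degree $s+1$, and \eqref{e:need} follows.

For $\epsilon=0$ the claim now gives surjectivity. For $\epsilon=1$, let $x$ lie in the kernel of $V_k([n-1])\to V_k([n])$. Placed in one summand of $K_1(V_k)_n$, it is a cycle and hence a boundary. The components of a boundary add up to zero in $V_k([n-1])$, so $x=0$.
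\end{proof}

\subsection{A criterion for connectivity.}

The next lemma contracts a sphere using a vertex that need not be adjacent to any of its vertices.

\begin{lem}\label{l:cone}
Let $f\colon Q\to\cK$ be a simplicial map from a PL triangulation $Q$ of $S^k$, and let $v$ be a vertex of $\cK$. Suppose that $\Lk(f\tau)\cap\Lk(v)$ is $(k-\dim\tau-1)$-connected for every simplex $\tau$ of $Q$. Then $f$ is null-homotopic.
\end{lem}

\begin{proof}
The dual cell $D(\tau)$ has dimension $k-\dim\tau$, and its boundary is the union of the $D(\tau')$ with $\tau'\supsetneq\tau$. For such $\tau'$ we have $\Lk(f\tau')\subset\Lk(f\tau)$. By induction on the dimension of the cells, the hypothesis therefore gives a map $f'\colon Q\to\cK$ with $f'(D(\tau))\subset\Lk(f\tau)\cap\Lk(v)$ for all $\tau$. This map lands in the star of $v$, so it is null-homotopic.

Both $f$ and $f'$ take $D(\tau)$ into the closed star of $f\tau$. These stars are contractible and decrease as $\tau$ increases, so a second induction over the cells gives a homotopy $f\simeq f'$.
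\end{proof}

\section{Lemmas on exceptional spheres}\label{s:spheres}

In this section $g$ is fixed, $M=M_g$ and $\cE=\cE_{[g]}$. An \emph{exceptional sphere} is a locally flat $2$-sphere in the interior of $M$ that represents an element of $\cE$. Its class is defined up to $\pm\pi$, so it has a well-defined type.

An open set $U\subset M$ is \emph{admissible} if it is connected and $\pi_1(U)\to\pi_1(M)$ is an isomorphism. Its preimage $\widetilde U\subset\widetilde M$ is then its universal cover. We say that $U$ \emph{carries} the classes in the image of $H_2(\widetilde U)\to H_2(\widetilde M)=\pi_2(M)$.

\subsection{Standard tools.}

\begin{fact}\label{f:top}
In a connected topological $4$-manifold without boundary:
\begin{itemize}
\item[(a)] A closed, locally flat surface has a normal vector bundle \cite[\S9.3]{FQ}.
\item[(b)] If $F$ and $F'$ are properly embedded, locally flat submanifolds, then $F$ can be made transverse to $F'$ by an isotopy supported in any given neighbourhood of $F\cap F'$ \cite[\S9.5]{FQ}, \cite{Qui88}.
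\item[(c)] The complement of a point has a smooth structure \cite[\S8.2]{FQ}, which may be chosen to agree with given charts near finitely many other points.
\end{itemize}
\end{fact}

For the last clause, cut out small coordinate balls, smooth what remains, and glue the balls back using uniqueness of smoothings in dimension three. We use (c) to replace paths by embedded arcs with product neighbourhoods that match given charts at their ends. A path can also be pushed off finitely many compact, locally flat submanifolds of codimension at least two, one at a time, however these meet each other.

\begin{fact}[{\cite[Lecture I]{Cas}}]\label{f:casson}
Let $Y$ be a union of closed, locally flat surfaces with transverse double points in a $4$-manifold $U$. Let $Y'$ be the result of a finger move along an arc joining two of the surfaces. Then $\pi_1(U\sm Y')$ is the quotient of $\pi_1(U\sm Y)$ by the relation $[m,m']=1$, where $m$ and $m'$ are the meridians at the ends of the arc, joined along the arc. The quotient map commutes with the maps to $\pi_1(U)$.
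\end{fact}

\begin{thm}[{Sphere embedding theorem, \cite{FQ}, \cite[Theorem B]{PRT}}]\label{t:sphere}
Let $U$ be a connected $4$-manifold, not necessarily compact, with good fundamental group. Suppose that $x,y\in\pi_2(U)$ satisfy $\widetilde\mu(x)=0$, $\lambda(x,y)=1$ and $w_2(y)=0$. Then $x$ is represented by a locally flat embedded sphere.
\end{thm}

Here $\widetilde\mu$ is the reduced self-intersection number. If $U$ is oriented and $\lambda(x,x)\in\Z$, then $\widetilde\mu(x)=0$ and $w_2(x)\equiv\lambda(x,x)\bmod2$. This follows from the identity $\lambda(x,x)=\mu(x)+\overline{\mu(x)}+\chi$, where $\chi$ is the normal Euler number of an immersed representative. The next lemma is the only place where goodness is used.

\begin{lem}\label{l:exist}
Suppose that $\pi$ is good and that an admissible set $U$ carries two classes $e,e'\in\cE$ of different types. Then $U$ contains an exceptional sphere of the type of $e$.
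\end{lem}

\begin{proof}
Lift the classes to $x,x'\in\pi_2(U)$ and put $y=x'-x$. Intersection numbers in $U$ and in $M$ agree, so $\lambda(x,x)=-1$, $\lambda(x,y)=1$ and $\lambda(y,y)=-2$. Apply Theorem \ref{t:sphere} to $U\sm\partial M$.
\end{proof}

\subsection{Complements.}

\begin{lem}\label{l:compl}
Let $U$ be admissible. Let $Y\subset U$ be a union of exceptional spheres $\Sigma_1,\dots,\Sigma_r$ of different types, meeting only in transverse double points.
\begin{itemize}
\item[(a)] The kernel of the surjection $\pi_1(U\sm Y)\to\pi$ is perfect.
\item[(b)] If the spheres are disjoint, then $U\sm Y$ is admissible.
\item[(c)] If $U\sm Y$ is admissible, it carries every class that is carried by $U$ and orthogonal to the $\Sigma_i$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\widetilde Y\subset\widetilde U$ be the preimage of $Y$. It is a locally finite union of spheres meeting in isolated points, so duality gives $H_2(\widetilde U,\widetilde U\sm\widetilde Y)\cong H^2_c(\widetilde Y)\cong\Z[\pi]^r$. We obtain an exact sequence
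\[
H_2(\widetilde U\sm\widetilde Y)\longrightarrow H_2(\widetilde U)\longrightarrow\Z[\pi]^r\longrightarrow H_1(\widetilde U\sm\widetilde Y)\longrightarrow0
\]
whose second map records the intersection numbers with the $\Sigma_i$. This proves (c). The matrix $\lambda(\Sigma_i,\Sigma_l)$ is minus the identity, so the second map is onto and $H_1(\widetilde U\sm\widetilde Y)=0$. This proves (a). By Fact \ref{f:top}(a), each sphere has a disc bundle neighbourhood with Euler number $-1$, whose boundary is $S^3$. So (b) follows from van Kampen's theorem.
\end{proof}

\subsection{Tethered spheres.}

\begin{defn}
A \emph{tethered sphere} $v$ with \emph{foot} $j\in[g]$ is a germ along $C_j$ of an open embedding $\phi$ of a neighbourhood of $C_j$ into $M$, such that $\phi$ is the identity near $b_j$ and $\phi_*(e_j)\in\cE$. We call $\phi_*(e_j)$ its \emph{class}, $\phi(E_j)$ its \emph{sphere} and $|v|=\phi(C_j)$ its \emph{core}. The arc in the core is its \emph{tether}.

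A \emph{system} $\sigma$ is a set of tethered spheres with disjoint cores, and $|\sigma|$ is the union of these cores. For $J\subset[g]$, the \emph{standard system} $\sigma_J$ consists of the germs of the identity along the $C_j$ with $j\in J$.
\end{defn}

The members of a system have different feet and different types, and a core meets $\partial M$ only at the point $b_j$. Once the spheres have been removed, disjoint tethers are properly embedded, locally flat submanifolds of codimension three. Removing them therefore preserves admissibility and does not change which classes are carried. In particular, if $U$ is admissible and $|\sigma|\subset U$, then $U\sm|\sigma|$ is admissible and satisfies the conclusion of Lemma \ref{l:compl}(c).

\begin{lem}\label{l:tether}
Let $\Sigma$ be an exceptional sphere and $e$ a class of its type. Let $O\subset M$ be a connected open set that contains $b_j$, meets $\Sigma$ and surjects onto $\pi$ on fundamental groups. Then there is a tethered sphere with foot $j$, class $e$ and sphere $\Sigma$ whose tether lies in $O$.
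\end{lem}

\begin{proof}
By Fact \ref{f:top}(a) there is an orientation-preserving homeomorphism $\phi$ from a neighbourhood of $E_j$ to a neighbourhood of $\Sigma$ with $\phi(E_j)=\Sigma$. Precomposing with complex conjugation and with elements of $U(2)$, we may arrange that it induces either orientation of $\Sigma$, and that it takes a short end segment of the arc of $C_j$ into $O$. Define $\phi$ to be the identity near a short segment at $b_j$.

The set $O\sm\Sigma$ is connected and surjects onto $\pi$ on fundamental groups. So the two segments can be joined by a path in its interior that gives $\Sigma$ the class $e$. By Fact \ref{f:top}(c) we may take the resulting tether to be an embedded arc, with a product neighbourhood matching the given charts at both ends. Both charts preserve orientation, so $\phi$ extends along the arc. The extension is a local homeomorphism that is injective on the compact set $C_j$, hence an embedding near $C_j$.
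\end{proof}

Let $G^0\leq G([g])$ be the subgroup acting trivially on $\pi_1(M)$ and on the orthogonal complement $\cE^\perp\subset\pi_2(M)$.

\begin{lem}\label{l:retether}
If two systems $\sigma,\sigma'$ have the same set of feet and the same set of spheres, then $h\sigma=\sigma'$ for some $h\in G^0$.
\end{lem}

The two systems are allowed to match feet with spheres in different ways.

\begin{proof}
Let $J$ be the set of feet and $R=\bigcup_{j\in J}R_j$. Represent the systems by open embeddings $\phi,\phi'$ of a neighbourhood of $\bigcup_{j\in J}C_j$. Let $\bar M$ be obtained from $M$ by collapsing each sphere of $\sigma$ to a point. The embeddings descend to open embeddings $\bar\phi,\bar\phi'\colon O\to\bar M$ of a neighbourhood $O$ of $R$ in $\bH$; in particular $\bar M$ is a manifold. They agree on a neighbourhood $O_0$ of the points $b_j$.

Shrinking the segments towards the boundary gives a diffeomorphism $\kappa$ of $O$ with $\kappa(R)\subset O_0$, isotopic to the identity with compact support in the interior of $O$. Let $a=\bar\phi\kappa\bar\phi^{-1}$ and $a'=\bar\phi'\kappa\bar\phi'^{-1}$, extended by the identity to $\bar M$. Near $R$ we have
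\[
a\bar\phi=\bar\phi\kappa=\bar\phi'\kappa=a'\bar\phi'.
\]
So $\bar h=a'^{-1}a$ satisfies $\bar h\bar\phi=\bar\phi'$ near $R$, and it permutes the collapsed points. Define $h\in\Homeo(M)$ to be $\bar h$ away from the spheres and $\phi'\phi^{-1}$ near them. Then $h\sigma=\sigma'$.

The complement of the spheres in $M$ is the complement of a finite set in $\bar M$, so it has the same $\pi_1$ and $\pi_2$ as $\bar M$. Since $\bar h$ is isotopic to the identity relative to the boundary, $h$ acts trivially on these groups. By Lemma \ref{l:compl}, $h$ acts trivially on $\pi_1(M)$ and on all classes orthogonal to the spheres. It also permutes the types of the spheres. Hence $h\in G^0$.
\end{proof}

\subsection{Positioning one sphere against many systems.}

The following proposition is our substitute for the Whitney trick. It does not make the new sphere disjoint from the given ones. In fact it adds intersections.

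\begin{prop}\label{p:key}
Let $U$ be admissible and let $\cL$ be a finite set of tethered spheres with cores in $U$, which may intersect arbitrarily. Let $\Sigma\subset U$ be an exceptional sphere whose type does not occur in $\cL$, and let $e$ be a class of this type. Let $j$ be a foot that does not occur in $\cL$, with $b_j\in U$.

Then there is a tethered sphere $v$ with foot $j$, class $e$ and core in $U$ such that, for every system $\sigma\subset\cL$, the set $U\sm(|\sigma|\cup|v|)$ is admissible. Moreover, this set carries every class that is carried by $U$ and orthogonal to $\sigma$ and $v$.
\end{prop}

\begin{proof}
Let $\Sigma_1,\dots,\Sigma_n$ be the spheres of $\cL$, let $Z$ be their union and let $Z'$ be the union of the tethers.

\textbf{Step 1.} (General position.)
Call a point of $Z\sm Z'$ \emph{regular} if all the $\Sigma_i$ that contain it coincide near it. Regular points are dense in each $\Sigma_i$. Indeed, $Z'\cap\Sigma_i$ and the frontiers in $\Sigma_i$ of the sets $\Sigma_i\cap\Sigma_l$ are closed and nowhere dense in $\Sigma_i$. Near a point in the interior of $\Sigma_i\cap\Sigma_l$ in $\Sigma_i$, the two spheres coincide by invariance of domain.

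We isotope $\Sigma$ in $U$ so that it misses $Z'$ and meets $Z$ only in finitely many regular points, transversely. First move it off the endpoints of the tethers. Then use Fact \ref{f:top}(b) to move it off the tethers one at a time, each time with support disjoint from the earlier ones.

Suppose that $\Sigma$ meets $Z_i=\Sigma_1\cup\dots\cup\Sigma_i$ in the required way. A point of $\Sigma\cap\Sigma_{i+1}$ lying in $Z_i$ is regular, so it is already an isolated, transverse intersection point. The rest of $\Sigma\cap\Sigma_{i+1}$ is compact and disjoint from $Z_i\cup Z'$. Make it transverse by an isotopy supported away from $Z_i\cup Z'$. Near each resulting intersection point the two spheres are coordinate planes, and a small slide of $\Sigma$ parallel to $\Sigma_{i+1}$ makes the point regular. This completes the induction.

\textbf{Step 2.} (The fundamental group for one system.)
Let $\sigma\subset\cL$ be a system and let $Y_\sigma$ be the union of its spheres. Put
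\[
\Pi=\pi_1(U\sm(Y_\sigma\cup\Sigma)),\qquad N=\ker(\Pi\to\pi).
\]
By Lemma \ref{l:compl}(b), both $U\sm Y_\sigma$ and $U\sm\Sigma$ have fundamental group $\pi$. So $N$ is generated by the meridians of $\Sigma$, and it is also generated by the meridians of $Y_\sigma$; here meridians may be joined to the basepoint along any path. It follows that $[N,N]$ is normally generated by the commutators $[m,m']$ of a meridian $m$ of $\Sigma$ with a meridian $m'$ of $Y_\sigma$.

By Lemma \ref{l:compl}(a) we have $N=[N,N]$. Since $N$ is the normal closure in $\Pi$ of a single meridian of $\Sigma$, \emph{finitely many} of these commutators normally generate it. Each of them is determined by a path from $\Sigma$ to $Y_\sigma$ with interior in the complement.

\textbf{Step 3.} (Finger moves for all systems at once.)
There are finitely many systems $\sigma\subset\cL$, so Step 2 gives finitely many paths in total. Slide their ends and move them slightly, so that they become disjoint embedded arcs, each running from $\Sigma\sm Z$ to a regular point of $Z\sm\Sigma$, with interiors disjoint from $Z\cup Z'\cup\Sigma$. This does not change the conjugacy classes of the commutators. Push a thin finger of $\Sigma$ along each arc and through $Z$. The result $\Sigma'$ is an embedded sphere isotopic to $\Sigma$ and disjoint from $Z'$.

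Fix a system $\sigma$. A finger whose arc does not end on $Y_\sigma$ is an isotopy of $\Sigma$ in $U\sm Y_\sigma$, so it does not change $\Pi$. A finger whose arc ends on $Y_\sigma$ kills a commutator lying in $N$, by Fact \ref{f:casson}. Among these commutators are the ones chosen for $\sigma$. Hence $\pi_1(U\sm(Y_\sigma\cup\Sigma'))=\Pi/N=\pi$, so $U\sm(Y_\sigma\cup\Sigma')$ is admissible and Lemma \ref{l:compl}(c) applies to it.

\textbf{Step 4.} (The tether.)
Let $v$ be given by Lemma \ref{l:tether} for $\Sigma'$ and $O=U\sm(Z\cup Z')$. For each system $\sigma$, the tethers of $\sigma$ and $v$ are disjoint, and each meets $Y_\sigma\cup\Sigma'$ only at its own endpoint. Removing them preserves the conclusions of Step 3.
\end{proof}

\section{Proof of stability}\label{s:proof}

\subsection{Overview of the proof.}

Assume that $\pi$ is good, and let $\Gamma$ stand for $G$ or $T$. When $\Gamma=T$ we take $\cA=\varnothing$, since $T$ does not depend on $\cA$. We apply Proposition \ref{p:criterion} to $V_q(S)=H_q(\Gamma(S))$. The $\mathrm{FI}$-module structure is constructed in \S\ref{ss:FI}. In \S\ref{ss:conn} we show that systems of tethered spheres form a highly connected complex, and in \S\ref{ss:trans} we find the orbits of its simplices. The spectral sequence is then constructed in \S\ref{ss:end}.

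\subsection{The FI-module structure.}\label{ss:FI}

We use repeatedly that a chain in the bar complex involves only finitely many group elements, and that inner automorphisms act trivially on homology.

For $S\subset S'$, let $\Gamma(S;S')\leq\Gamma(S)$ consist of the elements that are the identity near $R_j$ for all $j\in S'\sm S$. Blowing up identifies it with the subgroup of $\Gamma(S')$ whose elements are the identity near the corresponding $C_j$.

\begin{lem}\label{l:shrink}
The inclusion $\Gamma(S;S')\to\Gamma(S)$ is an isomorphism on homology. Under this isomorphism, the inclusion $\Gamma(S;S')\to\Gamma(S')$ induces the stabilisation map.
\end{lem}

\begin{proof}
Let $F\subset\Gamma(S)$ and $F'\subset\Gamma(S;S')$ be finite sets. Shrinking the segments $R_j$, $j\in S'\sm S$, towards the boundary gives an element $\kappa\in T(S)$ that moves them off the supports of the elements of $F$. If its support is close enough to the segments, then $\kappa$ commutes with $F'$. So conjugation by $\kappa^{-1}$ takes $F$ into $\Gamma(S;S')$ and fixes $F'$. Applied to a cycle, this proves surjectivity. Applied to a chain that bounds a cycle of the subgroup, it proves injectivity.

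The stabilisation map factors through a homomorphism $\Gamma(S)\to\Gamma(S;S')$, induced by the self-embedding of $M_S$ in Definition \ref{d:groups}. By isotopy extension, this embedding agrees on any given compact subset of the interior with an element of $T(S)$. So the composite $\Gamma(S)\to\Gamma(S;S')\to\Gamma(S)$ is the identity on homology.
\end{proof}

For $S\subset S'\subset S''$, the group $\Gamma(S;S'')$ lies in both $\Gamma(S;S')$ and $\Gamma(S';S'')$. Hence $V_q$ is a functor with respect to inclusions.

Let $\alpha$ be a finitely supported permutation of the positive integers. Choose a compactly supported smooth isotopy of $\bH$, starting at the identity, whose final map $\kappa_\alpha$ is, near each $R_j$, the translation taking it to $R_{\alpha(j)}$. Then $\kappa_\alpha$ lifts to homeomorphisms $M_S\to M_{\alpha(S)}$. Conjugation gives isomorphisms $V_q(S)\to V_q(\alpha(S))$, which commute with the maps induced by inclusions.

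Suppose that $\alpha(S)=S$. Cutting off the isotopy near $\partial\bH$ shows that the lift of $\kappa_\alpha$ agrees, on any given compact subset of the interior, with an element of $\Homeo(M_S)$ that acts trivially on $\pi$ and $\pi_2(W)$ and sends $e_j$ to $e_{\alpha(j)}$. This element lies in $G(S)$, and it lies in $T(S)$ if $\alpha$ fixes $S$ pointwise. In these cases conjugation by $\kappa_\alpha$ is the identity on $V_q(S)$. It follows that in general $V_q(S)\to V_q(\alpha(S))$ depends only on $\alpha|_S$. We have proved:

\begin{lem}\label{l:FI}
Each $V_q$ is an $\mathrm{FI}$-module, and $V_0$ is constant. If $\Gamma=G$, then the permutations of $S$ act trivially on $V_q(S)$.
\end{lem}

\subsection{The complex of tethered spheres.}\label{ss:conn}

Fix $g$ and use the notation of \S\ref{s:spheres}.

\begin{defn}
A \emph{board} is a subset $\Lambda\subset\cE\times[g]$ of one of two kinds.
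\begin{itemize}
\item A \emph{rectangular} board is a product $\cE'\times J$, where $\cE'$ is a union of types. Its \emph{rank} is the smaller of $|J|$ and the number of types in $\cE'$.
\item A \emph{diagonal} board is a set $\{(e_j,j)\mid j\in J\}$. Its \emph{rank} is $|J|$.
\end{itemize}
An open set $U\subset M$ is \emph{adapted} to $\Lambda$ if it is admissible and, for each $(e,j)\in\Lambda$, it carries $e$ and contains $b_j$. Let $\cK(U,\Lambda)$ be the simplicial complex whose vertices are the tethered spheres with core in $U$ and with (class, foot) in $\Lambda$, and whose simplices are the non-empty systems.
\end{defn}

For a simplex $\sigma$ with $s$ vertices, let $\Lambda_\sigma$ be the board obtained by deleting the types and the feet of $\sigma$. Its rank is at least $\operatorname{rank}\Lambda-s$, and
\[
\Lk(\sigma)=\cK(U\sm|\sigma|,\Lambda_\sigma).
\]
If $U$ is adapted to $\Lambda$, then $U\sm|\sigma|$ is adapted to $\Lambda_\sigma$ by Lemma \ref{l:compl}.

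\begin{thm}\label{t:conn}
Let $k\geq-1$. If $U$ is adapted to $\Lambda$ and $\operatorname{rank}\Lambda\geq2k+4$, then $\cK(U,\Lambda)$ is $k$-connected.
\end{thm}

\begin{proof}
We use induction on $k$, for all $U$ and $\Lambda$ at once. For $k=-1$ the complex is non-empty by Lemmas \ref{l:exist} and \ref{l:tether}. Let $k\geq0$. By induction it suffices to contract a given map $f\colon S^k\to\cK(U,\Lambda)$. Choose $(e,j)\in\Lambda$, and let $\Lambda'$ be obtained by deleting the type of $e$ and the foot $j$.

\textbf{Step 1.} (Freeing one type and one foot.)
We pass from $\cK(U,\Lambda')$ to $\cK(U,\Lambda)$ in two stages. First we add the vertices that have the type of $e$ and a foot other than $j$; there are none if $\Lambda$ is diagonal. Then we add the vertices with foot $j$. No two vertices added at the same stage are adjacent, so each stage consists of attaching cones.

The base of the cone with apex $w$ is $\cK(U\sm|w|,\Lambda'')$. At the second stage $\Lambda''=\Lambda_w$. At the first stage the foot $j$ is deleted as well. In both cases $\Lambda''$ has rank at least $2k+2$, so the base is $(k-1)$-connected by induction. Hence the pair $(\cK(U,\Lambda),\cK(U,\Lambda'))$ is $k$-connected. We may therefore assume that $f$ is a simplicial map from a PL triangulation $Q$ of $S^k$ into $\cK(U,\Lambda')$.

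\textbf{Step 2.} (Contracting the sphere.)
Let $\cL$ be the set of vertices in the image of $f$. By Lemma \ref{l:exist}, $U$ contains an exceptional sphere of the type of $e$. Let $v$ be the vertex with class $e$ and foot $j$ given by Proposition \ref{p:key}. For a $p$-simplex $\tau$ of $Q$ we have
\[
\Lk(f\tau)\cap\Lk(v)=\cK\bigl(U\sm(|f\tau|\cup|v|),\ \Lambda'_{f\tau}\bigr).
\]
By Proposition \ref{p:key}, the open set on the right is adapted to $\Lambda'_{f\tau}$. The rank of this board is at least
\[
(2k+4)-1-(p+1)\;\geq\;2(k-p-1)+4,
\]
and $-1\leq k-p-1<k$. By induction the complex is $(k-p-1)$-connected, and Lemma \ref{l:cone} shows that $f$ is null-homotopic.
\end{proof}

Put
\[
\cK^G=\cK(M,\cE\times[g]),\qquad\cK^T=\cK(M,\{(e_j,j)\mid j\in[g]\}).
\]
Both boards have rank $g$. The group $\Gamma([g])$ acts on $\cK^\Gamma$ by composition, preserving feet. The stabiliser of the standard system $\sigma_J$ is $\Gamma([g]\sm J;[g])$.

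\subsection{Orbits of simplices.}\label{ss:trans}

\begin{prop}\label{p:trans}
If $|J|\leq g-3$, then $\Gamma([g])$ acts transitively on the simplices of $\cK^\Gamma$ whose set of feet is $J$.
\end{prop}

\begin{proof}
We first show, by induction on $|J|$, that $G^0$ is transitive on these simplices of $\cK^G$. By induction we may suppose that the two simplices are $\tau\cup\{v\}$ and $\tau\cup\{v'\}$, where $\tau$ is possibly empty. Since $\tau$ has at most $g-4$ vertices, Theorem \ref{t:conn} gives an edge path from $v$ to $v'$ in $\Lk(\tau)$.

Let $\{w,w'\}$ be an edge of this path. Two applications of Lemma \ref{l:tether} give a system $\tau\cup\{u,u'\}$ in which $u$ has the foot of $w$ and the sphere of $w'$, and $u'$ has the foot of $w'$ and the sphere of $w$. By Lemma \ref{l:retether}, some element of $G^0$ takes $\tau\cup\{w,w'\}$ to this system. It fixes $\tau$ and takes the sphere of $w$ to the sphere of $w'$. Composing these elements along the path, we reduce to the case where $v$ and $v'$ have the same sphere. That case is Lemma \ref{l:retether}.

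Now let $\sigma$ be a simplex of $\cK^T$ with set of feet $J$, and choose $h\in G^0$ with $h\sigma_J=\sigma$. Then $h_*e_j=e_j$ for $j\in J$, and $h$ permutes the types of the other $e_l$. By repeated use of Lemma \ref{l:tether}, we can extend $\sigma_J$ to a system $\rho$ whose spheres are $E_1,\dots,E_g$ and whose member with foot $l$ has class $h_*e_l$, for every $l\in[g]$. Lemma \ref{l:retether} gives $h'\in G^0$ with $h'\sigma_{[g]}=\rho$. Then $h'$ fixes $\sigma_J$, and $h$ and $h'$ agree on $\pi_1(M)$, on $\cE^\perp=\pi_2(W)$ and on each $e_l$. So $hh'^{-1}$ lies in $T([g])$ and takes $\sigma_J$ to $\sigma$.
\end{proof}

\subsection{The spectral sequence.}\label{ss:end}

\begin{proof}[Proof of Theorems \ref{tA} and \ref{tB}]
Take $g=n$, and order the vertices of each simplex of $\cK^\Gamma$ by their feet. Let $D_s$ be the free abelian group on the simplices with $s$ vertices, with $D_0=\Z$. By Theorem \ref{t:conn}, the augmented chain complex $D_\bullet$ is exact in degrees $s$ with $2s\leq n-2$. So the hyperhomology spectral sequence
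\[
\sE^1_{s,q}=H_q(\Gamma([n]);D_s)
\]
satisfies condition (i) of Proposition \ref{p:criterion}.

The orbits of the standard systems span a subcomplex of $D_\bullet$ that is a direct summand in each degree. By Proposition \ref{p:trans} it is everything in degrees $s\leq n-3$. By Shapiro's lemma and Lemma \ref{l:shrink}, its contribution to $\sE^1_{\bullet,q}$ is
\[
\bigoplus_{|J|=s}H_q(\Gamma([n]\sm J;[n]))=K_s(V_q)_n,
\]
and the differential is the alternating sum of the maps induced by inclusions of stabilisers. This is condition (ii). In view of Lemma \ref{l:FI}, part (2) of Proposition \ref{p:criterion} for $\Gamma=G$ is Theorem \ref{tA}, and part (1) for $\Gamma=T$ gives Theorem \ref{tB}.
\end{proof}

\section{Proof of instability}\label{s:unstable}

\begin{proof}[Proof of Theorem \ref{tC}]
Let $L=H_2(M_g)$, an odd, indefinite, unimodular lattice. We construct a class $\theta\in H^p(O(L);\F_2)$ that vanishes on the stabiliser of $e_g$, and a homology class of $\Homeo(M_g)$ that it detects.

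\textbf{Step 1.} (The class.)
Let $D$ be the space of positive definite $p$-planes in $L\otimes\R$, which is a contractible manifold. For $v\in L$ with $v\cdot v=-1$, the planes orthogonal to $v$ form a closed, contractible submanifold $D_v$ of codimension $p$. These submanifolds form a locally finite family. Indeed, a plane $P\in D$ defines a Euclidean norm by reversing the sign of the form on $P^\perp$, and $v$ has norm one whenever $P\in D_v$.

If $P\in D_v\cap D_w$, then $v$ and $w$ lie in the negative definite space $P^\perp$, so $w=\pm v$ or $v\cdot w=0$. If $v$ is \emph{characteristic}, meaning that $v\cdot x\equiv x\cdot x\bmod2$ for all $x\in L$, then $v\cdot w$ is odd. In that case $D_v$ misses $D_w$ unless $w=\pm v$. So the union $Z$ of the $D_v$, over all characteristic $v$ of square $-1$, is a closed, $O(L)$-invariant submanifold of codimension $p$. Let $\theta$ be the image of its equivariant Thom class under
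\[
H^p_{O(L)}(D,D\sm Z;\F_2)\longrightarrow H^p_{O(L)}(D;\F_2)=H^p(O(L);\F_2).
\]

\textbf{Step 2.} (Vanishing on the stabiliser.)
The class $e_g$ is not characteristic, because $e_g\cdot e_{g-1}=0$. So $D_{e_g}$ is a contractible subset of $D\sm Z$, and it is invariant under the stabiliser of $e_g$. Hence $\theta$ restricts to zero on this stabiliser, and therefore on $\Homeo(M_{g-1})$.

\textbf{Step 3.} (A class detected by $\theta$.)
By the classification of odd indefinite forms and Freedman's classification \cite{Fre}, \cite[\S10.1]{FQ}, there is a homeomorphism
\[
X\# g\CPb\;\cong\;\#^p(S^2\times S^2)\# X',
\]
where $X'$ has intersection form $(-E_8)^m\oplus\langle-1\rangle$ and the same Kirby--Siebenmann invariant as $X$. We may assume that the deleted disc lies in $X'$. The generator $v$ of the summand $\langle-1\rangle$ is characteristic in $L$.

The product of two reflections is an orientation-preserving diffeomorphism of $S^2\times S^2$ that acts as $-1$ on $H_2$. Isotope it to be the identity on a disc, and apply it in each of the $p$ summands. The supports are disjoint, so we obtain a homomorphism $\Z^p\to\Homeo(M_g)$.

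Let $a_i,a_i'$ be the standard basis of the $i$th hyperbolic summand. The plane $P$ spanned by the vectors $a_i+a_i'$ lies in $D_v$ and is fixed by $\Z^p$. So the pullback of $\theta$ to $\Z^p$ is the top Stiefel--Whitney class of the normal representation $\mathrm{Hom}(P,\R v)$. This representation is the sum of the $p$ coordinate sign characters. Its top Stiefel--Whitney class is the product of the standard generators of $H^1(\Z^p;\F_2)$, which is non-zero on the fundamental class. By Step 2, the image of the fundamental class in $H_p(\Homeo(M_g))$ does not come from $H_p(\Homeo(M_{g-1}))$.
\end{proof}

\begin{rmk}[\emph{Optimality of the slope}]
Take $\cA=\varnothing$; this includes the full homeomorphism groups for $X=S^4$. The action on types gives homomorphisms from $G([g])$ to the symmetric groups $\mathfrak S_g$, compatible with stabilisation. Exchanging $x_{2i-1}$ and $x_{2i}$ inside disjoint balls gives a homomorphism $\Z^k\to G([2k])$. The fundamental class maps to $\xi^k$ in the ring $\bigoplus_nH_*(\mathfrak S_n;\F_2)$, where $\xi$ generates $H_1(\mathfrak S_2;\F_2)$.

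This ring is polynomial, and both $\xi$ and the generator of $H_0(\mathfrak S_1;\F_2)$ are among its polynomial generators \cite{Nak}. So $\xi^k$ is not in the image of stabilisation, and $H_k(G([2k-1]))\to H_k(G([2k]))$ is not surjective. The range in Theorem \ref{tA} is therefore optimal up to an additive constant.
\end{rmk}

\end{document}
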